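# The Komlós–Major–Tusnády approximation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every distribution on $\mathbb R^d$, we couple the empirical process of $n$ independent observations with its Gaussian limit so that the uniform error is $O(n^{-1/2}\log^d n)$. A bound of this form was known for $d=1$ (Komlós, Major and Tusnády, 1975) and for the uniform law on the square (Tusnády, 1977). For $d\ge3$ all previous bounds lost a power of $n$. We also show that no bound valid for all distributions can have exponent below $d-1$. The same method gives a dimension-free KMT theorem for bounded random vectors, a polylogarithmic Kiefer approximation, and new rates for VC-type classes. The proof uses Stein's method, with the Ornstein–Uhlenbeck semigroup run in one frequency band at a time.

## 1. Introduction

Let $X_1,X_2,\dots$ be i.i.d. with law $P$ on $\mathbb R^d$ and distribution function $F$. Put
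$$\nu_n(t)=\sum_{i\le n}\big(\mathbf 1\{X_i\le t\}-F(t)\big),\qquad t\in\mathbb R^d .$$
A *$P$-bridge* is a centred Gaussian process $B$ with covariance $F(s\wedge t)-F(s)F(t)$. The strong approximation problem asks how small a coupling can make $\|\nu_n-\sqrt nB\|_\infty$.

### Previous results

To our knowledge, the best previous bounds are the following. In the last two rows, logarithmic factors are omitted.

| Setting | Error | Source |
|---|---|---|
| $d=1$ | $\log n$ (optimal) | Komlós–Major–Tusnády [KMT] |
| $d=2$, uniform law | $\log^2n$; $\log^{3/2}n$ in a preprint | Tusnády [T]; Castelle [C] |
| $d\ge3$, uniform law | $n^{1/12}$ | Rio [R96], improving $n^{1/2-1/(2d)}$ [M, R94] |
| $d\ge2$, any law | $n^{1/3}$ | Borisov [Bor] for $d=2$; Dedecker–Merlevède–Rio [DMR] |

For the uniform law, Beck [Be] proved the lower bound $(\log n)^{(d-1)/2}$. For the sequential (Kiefer) approximation with $d\ge2$, the best rate was $n^{1/3}$ up to logarithms [DMR]. It has remained open whether a polylogarithmic error is possible when $d\ge3$, even for the uniform law.

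### New results

Throughout, $n\ge2$, and in each upper bound a single coupling works for all $x\ge0$.

**Theorem 1.** *There is a constant $C_d$, depending only on $d$, such that the following hold for every law $P$ on $\mathbb R^d$.*

*(a) The sample can be coupled with a $P$-bridge $B$ so that*
$$\mathbb P\Big(\|\nu_n-\sqrt nB\|_\infty>C_d(\log n)^{d-1}(\log n+x)\Big)\le e^{-x}.$$

*(b) The sample can be coupled with independent $P$-bridges $B_1,\dots,B_n$ so that*
$$\mathbb P\Big(\max_{k\le n}\Big\|\nu_k-\sum_{i\le k}B_i\Big\|_\infty>C_d(\log n)^{d}(\log n+x)\Big)\le e^{-x}.$$
*The infinite sequences can be coupled with almost sure error $O(\log^{d+1}n)$.*

**Theorem 2 (dimension-free KMT).** *Let $v_1,\dots,v_n$ be i.i.d. centred vectors in a Euclidean space, with $|v_i|\le1$. They can be coupled with i.i.d. centred Gaussian vectors $g_i$ of the same covariance so that, for every unit vector $u$,*
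$$\mathbb P\Big(\max_{k\le n}\Big|\sum_{i\le k}\langle u,v_i-g_i\rangle\Big|>C(\log n+x)\Big)\le e^{-x}.$$
*The constant $C$ is absolute.*

The constants in Zaitsev's multidimensional KMT theorem [Za] grow polynomially with the dimension. Recent dimension-free results give Euclidean error $n^{1/4}\log n$ under a trace condition [FSWW], or second-moment bounds for the eigencoordinates of the full sum [Ru].

**Theorem 3 (VC-type classes).** *Let $\mathcal F$ be a countable class of measurable $[-1,1]$-valued functions on a standard Borel space, and let $\kappa>2$. Suppose that for every probability measure $\mu$ and every $\varepsilon\in(0,1]$, $\mathcal F$ contains an $\varepsilon$-net in $L^2(\mu)$ of size at most $(a/\varepsilon)^\kappa$. Then for every $P$, the sample can be coupled with a centred Gaussian process $G$ of covariance $Pfg-Pf\,Pg$ so that*
$$\mathbb P\Big(\sup_{f\in\mathcal F}\Big|\sum_{i\le n}(f(X_i)-Pf)-\sqrt n\,G(f)\Big|>C_{a,\kappa}\,n^{1/2-1/\kappa}(\log n+x)\Big)\le e^{-x}.$$

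Under entropy assumptions alone, the exponent obtained in [CMU] is $1/2-1/(6+2\kappa)$. That paper also allows unbounded classes and non-identical distributions.

**Theorem 4 (lower bounds).** *Let $d\ge2$. There is $c_d>0$ such that for all large $n$, every coupling satisfies*
$$\mathbb P\big(\|\nu_n-\sqrt nB\|_\infty\le c_d(\log n)^{\alpha}\big)\le e^{-n}$$
*in each of the following cases:*

*(a) $P$ is uniform on $[0,1]^d$ and $\alpha=d-3/2$;*

*(b) $P$ is a suitable law depending on $n$, and $\alpha=d-1$.*

Thus the best exponent valid for all $P$ lies in $[d-1,d]$. We do not determine it exactly. Part (a) improves Beck's bound for every $d\ge3$.

### Method

Barbour [Ba] and Kasprzak [K] treat a whole path as one random vector. They compare it with the pre-limiting Gaussian vector of the same covariance, and solve the Stein equation with the Ornstein–Uhlenbeck (OU) semigroup of that Gaussian. This gives rates of order $n^{-1/2}$, up to logarithms, for smooth functionals in any dimension. Passing to the uniform distance by smoothing loses a power of $n$.

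We also use the OU semigroup, but read the solution of a Stein equation as a velocity field, which produces a coupling directly. Three further ideas are needed.

1. The semigroup is run in one frequency band at a time. The velocity in a coarse direction then involves only coarse bands (Section 3).
2. The sample is processed in about $\log n$ blocks, with an OU step between blocks. By hypercontractivity, the block errors add as if they were independent (Section 4).
3. For an arbitrary $P$, suitable bands come from the singular vectors of a Volterra operator (Section 5).

Several ingredients are borrowed. Hermite expansions of a transport velocity are due to Bonis [Bon], and Bessel's inequality is applied to such expansions in [FSWW]. Transporting one summand at a time follows Zhai [Zh]. Treating $d-1$ coordinates dyadically and the last as a prefix follows Nikolov's work on discrepancy [N]. The energy identity in Lemma 8 is that of the least-mean-squares filter [HSK].

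## 2. Conventions and standard tools

The letters $C,c$ denote positive constants, absolute unless indicated otherwise. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. To *glue* couplings is to join them along a common marginal using regular conditional distributions. In particular, a coupling of functions of two random elements extends to a coupling of the elements themselves.

We use the following facts. In them, $g$ is a standard Gaussian vector and $p\ge2$.

**(F1) Gaussian chaos** [J]. Put $\mathcal E(z,y)=\exp(\langle z,y\rangle-|z|^2/2)$. Then $\mathcal E(z,g)=\sum_{q\ge0}I_q(z^{\otimes q})/q!$, where $I_q$ is the multiple Wiener integral. For symmetric tensors $T$,
$$\|I_q(T)\|_p\le p^{q/2}\sqrt{q!}\,|T|,\qquad \|I_2(T)\|_p\le C\big(\sqrt p\,|T|+p\|T\|_{\rm op}\big).$$
The second bound is the Gaussian Hanson–Wright inequality.

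**(F2) Nelson's hypercontractivity** [J]. If $g,g'$ are jointly Gaussian standard vectors with cross-covariance $\rho I$ and $\rho^2\le1/2$, then $\|\mathbb E[\psi(g')\mid g]\|_3\le\|\psi(g')\|_2$.

**(F3) Bernstein's inequality.** A sum of independent centred variables bounded by $b$, with total variance $v^2$, has $L^p$ norm at most $C(v\sqrt p+bp)$.

**(F4) Superposition principle** [AGS, Theorem 8.2.1]. Let $(\mu_t)_{0\le t\le1}$ be a weakly continuous family of probability measures on a Euclidean space. Suppose that $\partial_t\mu_t+\operatorname{div}(w_t\mu_t)=0$ and that $\int_0^1\!\int|w_t|^{1+\varepsilon}d\mu_t\,dt<\infty$ for some $\varepsilon>0$. Then there is a process with $Y_t\sim\mu_t$ and $Y_1-Y_0=\int_0^1w_t(Y_t)\,dt$.

## 3. Replacing one summand

Let $I=Q_0\succeq Q_1\succeq\cdots$ be orthogonal projections of a Euclidean space, with $Q_k=0$ for $k\ge K$. Put $\Delta_k=Q_k-Q_{k+1}$.

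Fix $A,m\ge1$. Call a centred random vector $h$ *regular* if $\mathbb E|h|^2\le A^2$, if $\mathbb Ee^{\varepsilon|h|^2}<\infty$ for some $\varepsilon>0$, and if
$$\mathbb E\big[\langle h,w\rangle^2|Q_kh|^{2q}\big]\le\frac{A^2}{m}\,q!\,(A2^{-k})^{2q}|w|^2\tag{1}$$
for all $w$ and all integers $k,q\ge0$.

**Lemma 5.** *Let $h,h'$ be regular, with equal moments up to order $r\in\{2,3\}$. Let $g$ be an independent standard Gaussian vector. The laws of $g+h$ and $g+h'$ have a coupling whose difference $D$ satisfies*
$$\|\langle D,Q_lf\rangle\|_p\le\frac{C_A}{m}\big(p+\mathbf 1_{r=2}\sqrt{pK}\big)$$
*whenever $p\ge2$, $2^l\ge2A\sqrt p$, and $|\Delta_kf|\le2^k$ for all $k$.*

**Proof.** *Step 1: the Stein equation.* For $\theta\in[0,1]$ put $Q_{k,\theta}=Q_{k+1}+\theta\Delta_k$. Define
$$v_h(y)=\sum_{k<K}\int_0^1\mathbb E\big[\Delta_kh\;\mathcal E(Q_{k,\theta}h,y)\big]\,d\theta,\qquad v=v_{h'}-v_h .$$
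For smooth compactly supported $\Phi$, telescoping and the Gaussian shift formula give
$$\mathbb E\Phi(g+h)-\mathbb E\Phi(g)=\sum_k\int_0^1\mathbb E\langle\nabla\Phi(g+Q_{k,\theta}h),\Delta_kh\rangle\,d\theta=\mathbb E\langle\nabla\Phi(g),v_h(g)\rangle .$$
Hence
$$\mathbb E\Phi(g+h')-\mathbb E\Phi(g+h)=\mathbb E\langle\nabla\Phi(g),v(g)\rangle.\tag{2}$$

Let $\rho_0(y)=\mathbb E\,\mathcal E(h,y)$ and $\rho_1(y)=\mathbb E\,\mathcal E(h',y)$. These are the densities of $g+h$ and $g+h'$ relative to the law of $g$. Equation (2) is the weak form of the Stein equation $\langle y,v\rangle-\operatorname{div}v=\rho_1-\rho_0$. When $K=1$, $v$ is the usual solution $\int_0^\infty\nabla T_t(\rho_1-\rho_0)\,dt$, where $T_t$ is the OU semigroup.

*Step 2: the coupling.* Let $\mu_t$ have density $\rho_t=(1-t)\rho_0+t\rho_1$ relative to the law of $g$. Since $h$ and $h'$ are centred, Jensen's inequality gives $\rho_t\ge e^{-A^2/2}$. By (2), $\mu_t$ solves the continuity equation with velocity $v/\rho_t$.

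We have $\|\mathcal E(z,g)\|_{1+\varepsilon}=e^{\varepsilon|z|^2/2}$, so $v(g)\in L^{1+\varepsilon}$ for small $\varepsilon$. Thus (F4) applies. Put $D=Y_1-Y_0$. For every $w$, Minkowski's inequality gives
$$\|\langle D,w\rangle\|_p\le\int_0^1\big(\mathbb E\,|\langle v(g),w\rangle|^p\rho_t(g)^{1-p}\big)^{1/p}dt\le e^{A^2/2}\|\langle v(g),w\rangle\|_p.\tag{3}$$

*Step 3: chaos expansion.* Only bands with $k\ge l$ contribute in the direction $Q_lf$. By (F1),
$$\langle v_h(g),Q_lf\rangle=\sum_{k\ge l}\sum_{q\ge0}\frac{I_q(T_{k,q})}{q!},\qquad T_{k,q}=\int_0^1\mathbb E\big[\langle h,\Delta_kf\rangle(Q_{k,\theta}h)^{\otimes q}\big]d\theta .$$
The expansion is valid in $L^2$, because (1) gives $\mathbb E[\langle h,w\rangle^2e^{|Q_kh|^2}]<\infty$ for $k\ge l$.

The tensor $T_{k,q}$ depends only on the moments of $h$ of order $q+1$. The terms with $q<r$ therefore cancel in $v=v_{h'}-v_h$. We bound the remaining terms for $h$; the same bounds hold for $h'$.

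By (1) with $q=0$, $\operatorname{Cov}h\preceq(A^2/m)I$. Hence $|\mathbb E\psi h|\le Am^{-1/2}\|\psi\|_2$ for every scalar random variable $\psi$. Applying this to each coordinate of a random tensor $\Psi$ shows that, for any linear contraction $L$,
$$|\mathbb E[\Psi\otimes Lh]|\le Am^{-1/2}(\mathbb E|\Psi|^2)^{1/2}.\tag{4}$$
For $q\ge1$, (4) and (1) yield
$$|T_{k,q}|\le\frac{A^2}{m}\sqrt{(q-1)!}\,(A2^{-k})^{q-1}2^k .$$
Since $A2^{-k}\sqrt p\le2^{l-k-1}$, (F1) now gives
$$\sum_{k\ge l}\sum_{q\ge3}\frac{\|I_q(T_{k,q})\|_p}{q!}\le\frac{A^3p}{m}\sum_{k\ge l}\sum_{q\ge3}(A2^{-k}\sqrt p)^{q-2}\le\frac{2A^3p}{m}.$$
Together with (3), this settles the case $r=3$.

*Step 4: the second chaos.* Regard $T=\sum_{k\ge l}T_{k,2}$ as a symmetric matrix, and let $i\le j$. The block $\Delta_iT_{k,2}\Delta_j$ vanishes unless $k\le i$. For $k\le i$, apply (4) with $\Psi=\langle h,\Delta_kf\rangle\Delta_jQ_{k,\theta}h$. Since $|\Delta_jQ_{k,\theta}h|\le|Q_jh|$, (1) gives
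$$|\Delta_iT_{k,2}\Delta_j|\le A^32^{k-j}/m .$$
Summing over $k\le i$ and using symmetry, we get $|\Delta_iT\Delta_j|\le2A^32^{-|i-j|}/m$ for all $i,j$. Consequently
$$\|T\|_{\rm op}\le6A^3/m,\qquad |T|\le3A^3\sqrt K/m .$$
The second inequality in (F1) completes the proof. ∎

## 4. An abstract coupling theorem

Let $\Omega$ be a finite set, let $P$ be a probability measure with full support on $\Omega$, and put $H=L^2(P)$, with norm $|\cdot|$. For $X\sim P$, define the random vector $\xi\in H$ by
$$\langle\xi,w\rangle=w(X)-Pw .$$
Its covariance $\Gamma$ is the orthogonal projection onto $H_0=\{w:Pw=0\}$. Let $\gamma\sim N(0,\Gamma)$.

A *scale* is a family $(\Pi_s)_{s>0}$ of orthogonal projections of $H$, with increasing ranges, such that
$$\|w\|_\infty\le s|w|\qquad\text{for all }w\in\operatorname{ran}\Pi_s .\tag{5}$$
This forces $\Pi_s=0$ for $s<1$. Given a scale, put
$$\|f\|_*=\sup_{s>0}\max\big\{s\,|f-\Pi_sf|,\ \|f-\Pi_sf\|_\infty\big\}.$$
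This quantity is subadditive, and $|f|\le\|f\|_\infty\le\|f\|_*$.

**Theorem 6.** *Fix a scale, and let $S$ be a sum of $n$ independent copies of $\xi$. There is a coupling of $S$ with $Z\sim N(0,n\Gamma)$ such that, for all $f\in H_0$ and $p\ge2$,*
$$\|\langle S-Z,f\rangle\|_p\le C\|f\|_*\big(p+\sqrt{p\log n}\big).$$

We first treat a block of summands accompanied by a Gaussian vector of comparable variance. Call $\zeta$ *admissible* if $\zeta=\alpha\xi+a\gamma$, where $a\in[0,1]$ is a constant, $\alpha$ is a random variable in $[0,2]$, and $\alpha,\xi,\gamma$ are independent.

**Proposition 7.** *Let $\zeta,\zeta'$ be admissible, with equal moments up to order $r\in\{2,3\}$. Put $\sigma=\sqrt{m/8}$ and, using independent copies,*
$$U=\sigma\gamma+\sum_{i\le m}\zeta_i,\qquad U'=\sigma\gamma+\sum_{i\le m}\zeta_i' .$$
*The laws of $U$ and $U'$ have a coupling such that, for all $f\in H_0$ and $p\ge2$,*
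$$\|\langle U-U',f\rangle\|_p\le C\|f\|_*\big(p+\mathbf 1_{r=2}\sqrt{p\log 2m}\big).$$

**Proof.** We may replace the term $\sigma\gamma$ by $\sigma g$, with $g$ standard Gaussian on $H$. Applying $\Gamma$ afterwards restores the required laws and preserves inner products with $f\in H_0$.

Put $Q_k=\Pi_{\sigma2^{-k}}$. Then $Q_k=0$ for $k\ge K$, for some $K\le C\log2m$. Work in $\operatorname{ran}Q_0$, and let $h=Q_0\zeta/\sigma$ and $h'=Q_0\zeta'/\sigma$.

*Regularity.* By (5) and duality, $|\Pi_s\xi|\le2s$. Hence also $\mathbb E|\Pi_s\gamma|^2=\mathbb E|\Pi_s\xi|^2\le4s^2$. Writing $\zeta=\alpha\xi+a\gamma$, we obtain
$$|Q_kh|\le\psi_k:=4\cdot2^{-k}+|Q_k\gamma|/\sigma,\qquad \|\psi_k\|_{4q}\le C\sqrt q\,2^{-k}\quad(q\ge1).$$
For $w\in\operatorname{ran}Q_0$ we also have
$$\langle h,w\rangle^2\le\frac{16}{m}\big(4\langle\xi,w\rangle^2+\langle\gamma,w\rangle^2\big).$$
Multiply by $\psi_k^{2q}$ and take expectations. For the first term use the independence of $\xi$ and $\psi_k$, and for the second use Cauchy–Schwarz. Since $q^q\le e^qq!$, this gives (1) with an absolute constant $A$. The bound $|h|\le\psi_0$ gives the other two regularity conditions. The same argument applies to $h'$.

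*The coupling.* The vector $Q_0U/\sigma$ is a standard Gaussian vector plus $m$ independent copies of $h$. Replace these copies by copies of $h'$, one at a time. For each replacement, take the pair from Lemma 5 and add the same independent sum of the other $m-1$ summands to both members. Glue these $m$ couplings, and extend the result to a coupling of $U$ and $U'$.

*The estimate.* Let $\|f\|_*=1$, and let $l$ be the least integer with $2^l\ge2A\sqrt p$. We have $|\Delta_kf|\le|f-Q_{k+1}f|\le2^{k+1}/\sigma$, so Lemma 5 applies to $\sigma Q_0f/2$. Summing over the $m$ replacements gives
$$\|\langle U-U',Q_lf\rangle\|_p\le C\big(p+\mathbf 1_{r=2}\sqrt{pK}\big).$$

The remainder $f'=f-Q_lf$ satisfies $\|f'\|_\infty\le1$ and $|f'|\le2^l/\sigma\le C\sqrt{p/m}$. Thus $\langle U,f'\rangle$ is a Gaussian variable of variance at most $Cp$, plus a sum of independent centred terms bounded by $4$ with total variance at most $Cp$. By (F3), $\|\langle U,f'\rangle\|_p\le Cp$. The same holds for $U'$. ∎

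**Proof of Theorem 6.** Let $\beta$ be an independent Bernoulli$(1/8)$ variable. We use two moment matchings:

- $\xi$ and $2\beta\xi+\gamma/\sqrt2$ have equal moments up to order three;
- $2\beta\xi$ and $\gamma/\sqrt2$ have equal moments up to order two.

The first is used for every block. The second, which has the larger error, is used only once.

*Construction.* Write $n=m_0+\dots+m_J$ with $m_0=1$, $1\le m_{j+1}\le2m_j$ for $j<J$, and $J+1\le C\log n$. Set $m_{J+1}=0$. Draw $R_0\sim N(0,\Gamma/8)$.

Stage $j$ starts from $R_j\sim N(0,m_j\Gamma/8)$. It has three steps, each using fresh randomness.

1. Draw $S_j$, a sum of $m_j$ independent copies of $\xi$.
2. Given $R_j+S_j$, draw $(G_j,W_j)$ using the coupling of Proposition 7 with $r=3$. Here $G_j\sim N(0,5m_j\Gamma/8)$, $W_j$ is distributed as a sum of $m_j$ independent copies of $2\beta\xi$, and $G_j,W_j$ are independent. Put $D_j=R_j+S_j-G_j-W_j$.
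3. With $\theta_j=m_{j+1}/(5m_j)\le2/5$ and a fresh copy $\gamma_j$ of $\gamma$, put
$$R_{j+1}=\theta_jG_j+\big(\theta_j(1-\theta_j)\,5m_j/8\big)^{1/2}\gamma_j,\qquad L_j=G_j-R_{j+1}.$$

Then $R_{j+1}\sim N(0,m_{j+1}\Gamma/8)$, and $R_{j+1},L_j,W_j$ are independent. Later stages use only $R_{j+1}$ and fresh randomness. It follows that all the $L_j$ and $W_j$ are mutually independent.

The sum $S=\sum_jS_j$ has the required law. Since $R_{J+1}=0$,
$$S=W+L+\sum_jD_j-R_0 .\tag{6}$$
Here $W=\sum_jW_j$ is distributed as a sum of $n$ independent copies of $2\beta\xi$, and $L=\sum_jL_j\sim N(0,(n/2+1/8)\Gamma)$ is independent of $W$.

*Adding the block errors.* Let $\|f\|_*=1$ and $Y_j=\exp(\lambda\langle D_j,f\rangle)$. Each $\langle D_j,f\rangle$ is centred and has $L^p$ norm at most $Cp$ for all $p\ge2$. Expanding the exponential gives $\|Y_j\|_6\le e^{C\lambda^2}$ for $|\lambda|\le c$.

Define $\chi_j(R_j)=\mathbb E[Y_jY_{j+1}\cdots Y_J\mid R_j]$, with $\chi_{J+1}=1$. By construction,
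$$\chi_j(R_j)=\mathbb E\big[\,Y_j\;\mathbb E[\chi_{j+1}(R_{j+1})\mid G_j]\;\big|\;R_j\big].$$
For $j<J$, the normalized vectors $G_j$ and $R_{j+1}$ are standard Gaussian on $H_0$, with squared correlation $\theta_j\le1/2$. Jensen's inequality, Hölder's inequality and (F2) give
$$\|\chi_j(R_j)\|_2\le\|Y_j\|_6\,\big\|\mathbb E[\chi_{j+1}(R_{j+1})\mid G_j]\big\|_3\le\|Y_j\|_6\,\|\chi_{j+1}(R_{j+1})\|_2 .$$
This also holds trivially for $j=J$. Iterating, $\mathbb E\prod_jY_j\le\exp(C\lambda^2\log n)$ for $|\lambda|\le c$. Chernoff's bound then gives
$$\Big\|\sum_j\langle D_j,f\rangle\Big\|_p\le C\big(p+\sqrt{p\log n}\big).$$

*The last replacement.* Split off from $L$ an independent component with law $N(0,n\Gamma/8)$. Apply Proposition 7, with $m=n$ and $r=2$, to this component plus $W$. Add the rest of $L$, independently, to both sides. This couples $W+L$ with $Z'\sim N(0,(n+1/8)\Gamma)$, with error at most $C(p+\sqrt{p\log n})$ in direction $f$.

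Glue this coupling to (6), and put $Z=(n/(n+1/8))^{1/2}Z'$. Both $\langle Z-Z',f\rangle$ and $\langle R_0,f\rangle$ are Gaussian with variance at most $1$. The theorem follows. ∎

## 5. A scale for prefix functions

Now let $\Omega$ be totally ordered, and let $\phi$ map $\Omega$ into the unit ball of a Euclidean space. For a vector $u$ and a point $t\in\Omega$, define the *prefix function*
$$f_{u,t}(\omega)=\langle u,\phi(\omega)\rangle\,\mathbf 1\{\omega\le t\}.$$

**Lemma 8.** *There is a scale for which $\|f_{u,t}\|_*\le3|u|$ for all $u$ and $t$.*

**Proof.** Identify $\Omega$ with $\{1,\dots,N\}$. For $e\in H$ put
$$b_i=\sum_{j\ge i}\phi(j)e(j)P(j),\qquad b_{N+1}=0,\qquad (Ve)(i)=\tfrac12\langle\phi(i),b_i+b_{i+1}\rangle .$$
Then $|b_i|^2-|b_{i+1}|^2=2e(i)(Ve)(i)P(i)$. Summing this identity gives
$$\langle e,Ve\rangle\ge0,\qquad \|Ve\|_\infty^2\le\max_i|b_i|^2\le2\,|e|\,|Ve| .\tag{7}$$

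Let $\Pi_s$ and $\Pi_s'$ project onto the spans of the left and right singular vectors of $V$, respectively, with singular values at least $2/s^2$. Every $w\in\operatorname{ran}\Pi_s$ equals $Ve$ for some $e$ with $|e|\le s^2|w|/2$. So (7) implies (5), and $(\Pi_s)$ is a scale.

Fix $s>0$ and $f=f_{u,t}$ with $|u|=1$. Put $\eta=s^2/2$. By (7), $I+\eta V$ is invertible, so we can write $f=e+\eta Ve$. Downward induction on $i$ shows that $e(i)=0$ for $i>t$.

Put $z_i=u-\eta b_i$, so that $z_{t+1}=u$. For $i\le t$,
$$e(i)=\tfrac12\langle\phi(i),z_i+z_{i+1}\rangle,\qquad |z_i|^2-|z_{i+1}|^2=-2\eta\,e(i)^2P(i).$$
Hence $|z_i|\le1$ for all $i$, and
$$\|e\|_\infty\le1,\qquad |e|\le1/s .$$

With $e'=(I-\Pi_s')e$, we have
$$f-\Pi_sf=(e-\Pi_se)+\eta Ve' .$$
The first term has $L^2$ norm at most $1/s$ and, by (5), supremum norm at most $2$. The second has $L^2$ norm at most $|e'|\le1/s$. By (7),
$$\|\eta Ve'\|_\infty^2\le2\eta\,|e'|\,|\eta Ve'|\le1 .$$
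Thus $s|f-\Pi_sf|\le2$ and $\|f-\Pi_sf\|_\infty\le3$. ∎

**Corollary 9.** *There is a coupling of $S$ and $Z\sim N(0,n\Gamma)$ such that, for all $u$, $t$ and $x\ge0$,*
$$\mathbb P\big(|\langle S-Z,f_{u,t}\rangle|>C|u|(\log n+x)\big)\le e^{-x}.$$

**Proof.** Apply Lemma 8 to the map $(\phi,1)/\sqrt2$. Both $f=f_{u,t}$ and the constant $1$ are prefix functions for this map, and $|Pf|\le|u|$. Hence $\|f-Pf\|_*\le6\sqrt2\,|u|$. Apply Theorem 6 to $f-Pf$, and use Markov's inequality with $p=x+2$. ∎

## 6. Proof of Theorem 1(a)

*Uniform marginals.* Let $F_1,\dots,F_d$ be the marginal distribution functions. We can realize $X$ as $(F_1^{-1}(U_1),\dots,F_d^{-1}(U_d))$, where $U$ has uniform marginals. Then $X\le t$ exactly when $U\le(F_1(t_1),\dots,F_d(t_d))$. It therefore suffices to treat laws on $(0,1]^d$ with uniform marginals. For such laws $\mathbb E(B(s)-B(t))^2\le\|s-t\|_1$, and we take $B$ continuous.

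*Discretization.* Choose $N=2^M\in[n,2n)$. Let $\bar t$ be $t$ rounded down to the grid $N^{-1}\mathbb Z^d$.

The orthants at $t$ and $\bar t$ differ only within $d$ coordinate slabs of width $1/N$. There are $dN$ such slabs. The number of sample points in each is binomial with mean at most $1$, so it exceeds $y$ with probability at most $e^{2-y}$.

The Gaussian variables $\sqrt n(B(t)-B(\bar t))$ have variance at most $d$. By Dudley's entropy bound, their expected supremum is at most $C_d\sqrt{\log n}$.

A union bound and Gaussian concentration therefore give, with probability at least $1-e^{-x}$,
$$\sup_t|\nu_n(t)-\nu_n(\bar t)|+\sqrt n\sup_t|B(t)-B(\bar t)|\le C_d(\log n+x).\tag{8}$$

*Coupling on the grid.* Let $\Omega\subset\{1,\dots,N\}^d$ be the support of $\lceil NX\rceil$. Order it by the last coordinate, breaking ties arbitrarily. Let $R$ range over products of $d-1$ dyadic intervals of $\{1,\dots,N\}$, and put
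$$\phi(\omega)=(M+1)^{-(d-1)/2}\big(\mathbf 1\{(\omega_1,\dots,\omega_{d-1})\in R\}\big)_R .$$
Each point lies in $(M+1)^{d-1}$ such boxes, so $|\phi|=1$.

Each interval $\{1,\dots,k\}$ is a disjoint union of at most $M+1$ dyadic intervals. Consequently, the indicator of every grid orthant is a prefix function $f_{u,t}$ with $|u|\le(M+1)^{d-1}$.

Apply Corollary 9 and take a union bound over the $N^d$ grid orthants. This couples the restrictions of $\nu_n$ and $\sqrt nB$ to the grid, with error at most $C_d(\log n)^{d-1}(\log n+x)$ outside an event of probability $e^{-x}$. Extend the coupling by gluing, and add (8). ∎

## 7. Proofs of Theorem 2 and Theorem 1(b)

**Proof of Theorem 2.** *Step 1: comparing two bounded walks.* Let $v,v'$ be centred and finitely supported, with equal covariances and norms at most $2$. We claim that their random walks $S_k,S_k'$ can be coupled so that, for every unit vector $u$,
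$$\mathbb P\Big(\max_{k\le n}|\langle u,S_k-S_k'\rangle|>C(\log n+x)\Big)\le e^{-x}.\tag{9}$$

Attach to the $v_i$ independent uniform times $\tau_i\in\{1,\dots,n\}$, and let $N(t)=\#\{i:\tau_i\le t\}$. List the $v_i$ by increasing time, breaking ties by index. The reordered vectors are still i.i.d. Let $S_k$ be their partial sums. Then
$$Y(t):=\sum_i(v_i,1)\mathbf 1\{\tau_i\le t\}-(0,t)=\big(S_{N(t)},\,N(t)-t\big).$$

Apply Corollary 9 to the pairs $(\tau,v)$, ordered first by time, with $\phi=(v,1)/3$. This couples $Y$ with a Gaussian process whose law depends only on $n$ and $\operatorname{Cov}v$. Do the same for $v'$, and glue along that Gaussian process.

Put $y=C(\log n+x)$. With probability at least $1-e^{-x}$, the following hold for all $t$:
$$|\langle u,S_{N(t)}-S'_{N'(t)}\rangle|\le y,\qquad|N(t)-N'(t)|\le y,\qquad N(t)-N(t-1)\le y .$$
The first two come from Corollary 9 and a union bound, and the third is a binomial tail bound. Given $k$, choose $t$ with $N(t-1)<k\le N(t)$. Since all steps have norm at most $2$, we get $|\langle u,S_k-S'_k\rangle|\le7y$. This proves (9).

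*Step 2: iteration.* Suppose that $v$ is finitely supported and $|v|\le1$. Let $S^{(j)}$ be a walk of length $2^jn$ with steps distributed as $v$.

Apply (9), with length $2^jn$, to $v$ and $v'=(v_1+v_2)/\sqrt2$. This couples $(S^{(j)}_k)_k$ with $(S^{(j+1)}_{2k}/\sqrt2)_k$. Glue these couplings over all $j\ge0$, and put $T^{(j)}_k=2^{-j/2}S^{(j)}_{2^jk}$ for $k\le n$. Outside an event of probability $e^{-x-j-1}$,
$$\max_{k\le n}|\langle u,T^{(j)}_k-T^{(j+1)}_k\rangle|\le C2^{-j/2}(\log n+x+j).$$

Both the errors and the exceptional probabilities are summable. Taking $u$ in a basis shows that $T^{(j)}$ converges almost surely. By the central limit theorem, its limit is the required Gaussian walk. Summing the displayed bounds proves the theorem for finitely supported $v$.

*Step 3: general laws.* Approximate $v$ by its conditional expectations on finite partitions. The resulting couplings are tight, and every weak limit has the required marginals. The events in the theorem are open, so their probability bounds pass to the limit. ∎

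**Proof of Theorem 1(b).** Repeat Section 6, but define $\phi$ using dyadic boxes in all $d$ coordinates. Every grid orthant then has indicator $\langle u,\phi\rangle$ with $|u|\le(M+1)^d$. Apply Theorem 2 to the i.i.d. copies of $(\phi-P\phi)/2$, and take a union bound over the grid.

The estimate (8) holds uniformly over the partial sums. For the empirical part, this is because slab counts increase with $k$. For the Gaussian part, it follows from Lévy's maximal inequality. This proves the tail bound.

For the almost sure statement, concatenate independent couplings on blocks of lengths $2^{2^j}$. Take $x=2^j$ in block $j$ and apply the Borel–Cantelli lemma. The errors of the blocks up to the one containing $n$ sum to $O(\log^{d+1}n)$. ∎

## 8. Proof of Theorem 3

In this section, constants may depend on $a$ and $\kappa$.

*Features bounded in mean square.* Fix $\mu$ and $\varepsilon\in(0,1)$, and let $K$ be the least integer with $2^{-K}\le\varepsilon$. For $1\le k\le K$ choose $2^{-k}$-nets $\mathcal N_k\subset\mathcal F$ in $L^2(\mu)$ as in the hypothesis. Put $\mathcal N_0=\{0\}$. Give each $g\in\mathcal N_k$ a parent $g^-\in\mathcal N_{k-1}$ within distance $2^{1-k}$.

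Let $\phi$ have coordinates $2^{-k(\kappa-2)/4}(g-g^-)$, for $1\le k\le K$ and $g\in\mathcal N_k$. By telescoping, each element of $\mathcal N_K$ equals $\langle u,\phi\rangle$ for some $u$. Both $\mu|\phi|^2$ and $|u|^2$ are at most $C2^{K(\kappa-2)/2}$. After rescaling,
$$\mu|\phi|^2\le\tfrac12,\qquad|u|^2\le C\varepsilon^{2-\kappa}.$$

*Features bounded pointwise.* Let $\Omega_0$ be the whole space and put $\varepsilon_j=2^{j/4}n^{-1/\kappa}$. As long as $\varepsilon_j<1$ and $P(\Omega_j)>0$, construct $\phi_j$ as above for $\mu=P(\cdot\mid\Omega_j)$ and $\varepsilon=\varepsilon_j$. Then set $\Omega_{j+1}=\Omega_j\cap\{|\phi_j|>1\}$. Markov's inequality gives $P(\Omega_j)\le2^{-j}$.

Let $\phi=\bigoplus_j\phi_j\mathbf 1_{\Omega_j\setminus\Omega_{j+1}}$, so that $|\phi|\le1$. Every $f\in\mathcal F$ has an approximant $\tilde f=\langle u_f,\phi\rangle$, with values in $[-1,1]$, such that
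$$|u_f|^2\le C\sum_{j\ge0}\varepsilon_j^{2-\kappa}\le Cn^{1-2/\kappa},\qquad P(f-\tilde f)^2\le\sum_{j\ge0}2^{-j}\varepsilon_j^2\le Cn^{-2/\kappa}.$$

*The coupling.* Apply Theorem 2 to $(\phi-P\phi)/2$. By gluing, extend the Gaussian sum to $\sqrt n\,G$, indexed by $\mathcal F$ and the coordinates of $\phi$.

Choose an $n^{-1/2}$-net of $\mathcal F$ in $L^2(P)$, of size polynomial in $n$. For $f$ in this net, Theorem 2 bounds the error at $\tilde f$. Bernstein's inequality and the Gaussian tail bound control each process separately at $f-\tilde f$. A union bound gives the asserted estimate on the net.

It remains to control the differences $f-g$ with $f,g\in\mathcal F$ and $P(f-g)^2\le1/n$. They form a bounded class with polynomial uniform covering numbers. The standard entropy maximal inequalities bound the expected suprema of both unnormalized processes over this class by $C\log n$. Talagrand's inequality and Gaussian concentration then give the bound $C(\log n+x)$ outside probability $e^{-x}$ (see [GN, Chapters 2–3]). ∎

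## 9. Proof of Theorem 4

For $k\in\{1,2,\dots\}^d$, define two orthonormal systems on $[0,1]^d$:
$$e_k(y)=\prod_{j=1}^d\sqrt2\sin(2\pi k_jy_j),\qquad c_k(y)=\prod_{j=1}^d\sqrt2\cos(2\pi k_jy_j).$$
Put $\Lambda_k(h)=(-2\pi)^dk_1\cdots k_d\int hc_k$. Direct integration gives $\Lambda_k(\mathbf 1\{y\le\cdot\})=e_k(y)$.

The number of indices with $k_1\cdots k_d\le R$ is of order $R(\log R)^{d-1}$. We can therefore choose $m$ indices with $k_1\cdots k_d\le C_dm(\log m)^{1-d}$. Write $\Lambda$ and $e$ for the corresponding vectors in $\mathbb R^m$. Bessel's inequality gives
$$|\Lambda(h)|\le C_d\,m(\log m)^{1-d}\|h\|_\infty.\tag{10}$$
Moreover, $\Lambda(\nu_n)=\sum_i(e(X_i)-Pe)$, and $\Lambda(B)$ is Gaussian with covariance $\Sigma=\operatorname{Cov}e(X)$.

Suppose that $m\ge n$ and that the following two conditions hold.

- (i) $\det\Sigma\ge e^{-m}$.
- (ii) $\Lambda(\nu_n)/\sqrt n$ always lies within distance $1$ of a fixed set of at most $e^{3dm}$ points.

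By (i), $\Lambda(B)$ has density at most $(e/2\pi)^{m/2}$. It therefore lies in any given ball of radius $2\varepsilon\sqrt m$ with probability at most $(2e\varepsilon)^m$.

Choose $\varepsilon$ with $2e\varepsilon=e^{-3d-1}$, and take $n$ so large that $\varepsilon\sqrt m\ge1$. By (ii) and a union bound, every coupling satisfies
$$\mathbb P\big(|\Lambda(\nu_n/\sqrt n-B)|\le\varepsilon\sqrt m\big)\le e^{-m}.$$
By (10), with probability at least $1-e^{-n}$,
$$\|\nu_n-\sqrt nB\|_\infty>c_d\sqrt{n/m}\,(\log m)^{d-1}.\tag{11}$$

**(a)** Let $P$ be uniform and $m=\lceil n\log n\rceil$. Then $\Sigma=I$, so (i) holds. The map $e$ is $C_dm^{3/2}$-Lipschitz. For large $n$, rounding the sample to a grid of mesh $n^{-3}$ therefore changes $n^{-1/2}\sum_ie(X_i)$ by at most $1$. There are $n^{3dn}\le e^{3dm}$ rounded samples, so (ii) holds. Now (11) gives the exponent $d-3/2$.

**(b)** Let $m=n$. The constant $1$ and the coordinates of $e$ are orthonormal. Hence the squared determinant of the matrix with rows $(1,e(y_i))$, $0\le i\le m$, has mean $(m+1)!$ when the $y_i$ are independent and uniform. Choose points at which it is at least $(m+1)!$, and let $P$ be uniform on them. Then
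$$\det\Sigma\ge\frac{(m+1)!}{(m+1)^{m+1}}\ge e^{-m}.$$
There are only $\binom{n+m}{m}\le4^m$ possible empirical measures, so (ii) holds. Now (11) gives the exponent $d-1$. ∎
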